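\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb E\,}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\allowdisplaybreaks[3]

\title{On the secrecy function of stable lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Regev and Stephens-Davidowitz states that $\mathbb Z^n$ has the largest theta function among the stable lattices of dimension $n$. We prove it, in all dimensions and at all parameters, for lattices with an irreducible automorphism group. For arbitrary stable lattices, and so for all unimodular lattices, we prove it without any loss on average over the parameter, and up to a factor $1.00003^n$ at each parameter. We also deduce lower bounds for the secrecy functions of $\ell$-modular lattices.
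\end{abstract}

\maketitle

\section{Introduction}

In lattice coding for the Gaussian version of Wyner's wiretap channel \cite{Wyner}, the eavesdropper's chance of success is controlled by the theta function
\[\Theta_\Lambda(y)=\sum_{x\in\Lambda}e^{-\pi\|x\|^2y},\qquad y\in\mathbb R_+.\]
Following Belfiore and Oggier \cite{BO}, one compares a lattice $\Lambda$ of dimension $n$ and volume $\nu^n$ with the cubic lattice of the same volume by means of the secrecy function
\[\Xi_\Lambda(y)=\frac{\vartheta_3^n(\nu^2y)}{\Theta_\Lambda(y)},\qquad\text{where }\vartheta_3=\Theta_{\mathbb Z}.\]
For unimodular lattices its maximum is expected to lie at $y=1$; this is the conjecture of Belfiore and Sol\'e \cite{BS}. The analogue for $\ell$-modular lattices was disproved by Ernvall-Hyt\"onen and Sethuraman \cite{EHS} for $\ell=4$, and by Ernvall-Hyt\"onen and Vesalainen \cite{EHV} for all $\ell>1$. In these counterexamples $\Xi_\Lambda<1$ everywhere, so that the lattice is worse than the cubic one. This raises a more basic question than the location of the maximum: which lattices can be worse than the cubic lattice?

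Each of the counterexamples has a sublattice denser than the lattice itself. A lattice is called \emph{stable} if its volume is $1$ and each of its nonzero sublattices has volume at least $1$. Every unimodular lattice is stable. The sharp form of the reverse Minkowski theorem, proposed by Regev and Stephens-Davidowitz \cite{RS2}, predicts that
\[\Theta_\Lambda(y)\leqslant\vartheta_3^n(y)\]
for all stable $\Lambda$ and all $y$. Bollauf and Lin \cite{BL} posed the unimodular case in the context of wiretap coding.

Regev and Stephens-Davidowitz proved the inequality when $y$ or $1/y$ is at least $(n+2)/(2\pi)$, and they showed that $\Theta_\Lambda(y)\leqslant3/2$ when $y\geqslant100\,(\log n+2)^2$. With Eisenberg \cite{ERS} they proved an analogue for the Epstein zeta function. Letwin, Reis and Rothvoss \cite{LRR} recently obtained a reverse Minkowski theorem from a characterization of stability which holds up to a universal dilation. For the whole range of $y$, Kominers proved the inequality for unimodular lattices with $n\leqslant32$ \cite{K1} and for those coming from binary self-dual codes \cite{K2}, and Shi, Dai and Sol\'e \cite{SDS} proved it for extremal unimodular lattices.

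We will prove the conjectured inequality for all $n$ and all $y$ whenever the automorphism group of $\Lambda$ acts irreducibly on $\mathbb R^n$. No integrality is assumed. For an arbitrary stable lattice we will prove that
\[\int\limits_0^\infty\left(\Theta_\Lambda^{1/n}(y)-\vartheta_3(y)\right)\sqrt y\dd y\leqslant0,\]
and that for $y\geqslant1$
\[\Theta_\Lambda^{1/n}(y)\leqslant1+\gamma\,e^{-\pi y},\qquad\text{where}\quad\gamma=\frac{e^\pi}{4\pi-1}=2.000687\ldots\]
The latter should be compared with $\vartheta_3(y)=1+2\,e^{-\pi y}+\ldots$ At $y=1$ it gives $1.086457\ldots$, and the conjectured value is $1.086434\ldots$ We have not been able to close this gap, so the pointwise conjecture for general stable lattices remains open. Nor do we settle the conjecture of Belfiore and Sol\'e.

The starting point of the proofs is the rotation argument of Regev and Stephens-Davidowitz \cite{RS1}, which goes back to Riemann's theta relations and is close to Ginibre's method \cite{Ginibre}. Combined with Lagrange's identity, it gives a correlation inequality which is sharp for $\mathbb Z^n$. Roughly speaking, this inequality says that the $n$th root of a theta function in dimension $n$ satisfies, as an inequality, the differential equation of a theta function in dimension one. The idea of studying an extremal stable lattice is taken from \cite{SW,RS2}.

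The correlation inequality is proved in Section \ref{correlation}. Section \ref{irreducible} deals with irreducible automorphism groups, and Section \ref{general} with arbitrary stable lattices. In Section \ref{secrecy} we return to $\ell$-modular lattices. Most of the work lies in two lemmas, which are proved in Sections \ref{technical-convolution} and \ref{technical-moment}.

\section{A correlation inequality}\label{correlation}

Inequalities between Hermitian matrices refer to the positive semidefinite order. We write $A^\dagger$ for the conjugate transpose and $\|A\|^2=\tr AA^\dagger$. For a complex random variable, $\Var f=\E|f|^2-|\E f|^2$.

A \emph{discrete Gaussian} is a random point $\xi$ of a lattice $\Gamma$ which takes each value $x$ with probability proportional to $e^{-\pi x^TQx}$, where $Q$ is positive definite. By Poisson summation, the sum $\sum_{x\in\Gamma}e^{-\pi(x+u)^TQ(x+u)}$ is largest at $u=0$. Its second derivatives there give
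\begin{equation}\label{covariance}
\E\xi\xi^T\leqslant(2\pi Q)^{-1}.
\end{equation}
We denote by $X_{\Lambda,y}$ the discrete Gaussian on $\Lambda$ with $Q=yI$. If $\Lambda$ has dimension $n$ and volume $1$, then Poisson summation and logarithmic differentiation give
\begin{equation}\label{duality}
\Theta_{\Lambda^\ast}(1/y)=y^{n/2}\,\Theta_\Lambda(y),\qquad
y\,\E\|X_{\Lambda,y}\|^2+\frac1y\,\E\|X_{\Lambda^\ast,1/y}\|^2=\frac n{2\pi}.
\end{equation}

\begin{lemma}\label{correlation-lemma}
Let $a,b\in\mathbb C^n$ be $\mathbb R$-linear functions of one discrete Gaussian. Then
\[\Var(b^\dagger a)\leqslant\Cov\left(\|a\|^2,\|b\|^2\right)+\tr\left(\E aa^\dagger\,\E bb^\dagger\right)-\|\E ab^\dagger\|^2.\]
If $n=1$ and $a$ and $b$ are real, then equality holds.
\end{lemma}

\begin{proof}
Let $\xi\in\Gamma$ be the discrete Gaussian. The fourth cumulant of linear forms $l_1,\ldots,l_4$ in $\xi$,
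\[\kappa(l_1l_2l_3l_4)=\E l_1l_2l_3l_4-\E l_1l_2\,\E l_3l_4-\E l_1l_3\,\E l_2l_4-\E l_1l_4\,\E l_2l_3,\]
is symmetric and multilinear, and so it defines a linear functional on quartic forms. We claim that $\kappa(p^2)\geqslant0$ for every quadratic form $p(\xi)=\xi^TA\xi$ with $A$ real and symmetric.

Let $\xi'$ be an independent copy of $\xi$. The pair $(u,u')=(\xi+\xi',\xi-\xi')$ runs over all pairs of lattice points congruent modulo $2\Gamma$, with weight $e^{-\pi u^TQu/2}\,e^{-\pi u'^TQu'/2}$. Given their common class, $u$ and $u'$ are therefore independent and identically distributed. Thus $\Cov(p(u),p(u'))$ is the variance of a conditional expectation, and
\[0\leqslant\Cov(p(u),p(u'))=2\Var p(\xi)-4\,\E(\xi^TA\xi')^2=2\,\kappa(p^2).\]

Since $\|a\|^2\|b\|^2-|b^\dagger a|^2=\sum_{j<k}|a_jb_k-a_kb_j|^2$ is a sum of squares of real quadratic forms, we get $\kappa(|b^\dagger a|^2)\leqslant\kappa(\|a\|^2\|b\|^2)$. With $D=\E ab^T$, the two sides are
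\begin{align*}
\kappa\left(|b^\dagger a|^2\right)&=\Var(b^\dagger a)-\tr\left(\E aa^\dagger\,\E bb^\dagger\right)-\sum_{j,k}D_{jk}\overline{D_{kj}},\\
\kappa\left(\|a\|^2\|b\|^2\right)&=\Cov\left(\|a\|^2,\|b\|^2\right)-\|\E ab^\dagger\|^2-\|D\|^2.
\end{align*}
The inequality follows, as $\sum D_{jk}\overline{D_{kj}}\leqslant\|D\|^2$. For $n=1$ both estimates are identities.
\end{proof}

\section{Conjecture of Regev and Stephens-Davidowitz}\label{irreducible}

The following statement was raised as a question in \cite{RS2}.

\begin{conjecture}[Regev and Stephens-Davidowitz]\label{main-conjecture}
If $\Lambda$ is a stable lattice of dimension $n$, then $\Theta_\Lambda(y)\leqslant\vartheta_3^n(y)$ for all $y\in\mathbb R_+$.
\end{conjecture}

We say that a lattice in $\mathbb R^n$ has an \emph{irreducible automorphism group} if no subspace other than $0$ and $\mathbb R^n$ is invariant under all the orthogonal maps which preserve the lattice.

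\begin{theorem}\label{irreducible-theorem}
Let $\Lambda$ be a lattice of dimension $n$ and volume $1$ with an irreducible automorphism group. Then either $\Theta_\Lambda=\vartheta_3^n$ identically, or
\[\Theta_\Lambda(y)<\vartheta_3^n(y)\qquad\text{for all }y\in\mathbb R_+.\]
\end{theorem}

\begin{proof}
Write $\Phi=\Theta_\Lambda^{1/n}$ and $(f\ast g)(t)=\int_0^tf(t-u)\,g(u)\dd u$. By Lemma \ref{convolution-lemma} below,
\begin{equation}\label{riccati}
\Phi(t)+2t\,\Phi'(t)\geqslant(\Phi\ast\Phi)'(t)\quad\text{and}\quad
\vartheta_3(t)+2t\,\vartheta_3'(t)=(\vartheta_3\ast\vartheta_3)'(t).
\end{equation}

Suppose that $\Phi\geqslant\vartheta_3$ at some point. By \eqref{duality}, the ratio $\Phi/\vartheta_3$ tends to $1$ both at $0$ and at $\infty$. Hence it attains its maximum $\lambda\geqslant1$ at some $t\in\mathbb R_+$. The function $\psi=\lambda\vartheta_3-\Phi$ is nonnegative, and $\psi(t)=\psi'(t)=0$. The function $g=\lambda\vartheta_3+\Phi$ has a strictly negative derivative, and
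\[g\ast\psi=\lambda^2\,\vartheta_3\ast\vartheta_3-\Phi\ast\Phi.\]
For $h>0$, we have
\[(g\ast\psi)(t+h)-(g\ast\psi)(t)=\int\limits_0^t\bigl(g(t+h-u)-g(t-u)\bigr)\,\psi(u)\dd u+\int\limits_t^{t+h}g(t+h-u)\,\psi(u)\dd u.\]
The last integral is $O(h^{5/2})$, since $g(u)=O(u^{-1/2})$ near $0$. By Fatou's lemma,
\[(g\ast\psi)'(t)\leqslant\int\limits_0^tg'(t-u)\,\psi(u)\dd u.\]

Put $c=\vartheta_3(t)+2t\,\vartheta_3'(t)=2\sqrt t\,\frac{\mathrm d}{\mathrm dt}\vartheta_3(1/t)$, which is positive. Now \eqref{riccati} gives
\[\lambda c=\Phi(t)+2t\,\Phi'(t)\geqslant\lambda^2c-(g\ast\psi)'(t)\geqslant\lambda^2c+\int\limits_0^t|g'(t-u)|\,\psi(u)\dd u.\]
Therefore $\lambda=1$ and $\psi$ vanishes on $\left]0,t\right[$. By analyticity, $\Phi=\vartheta_3$ everywhere.
\end{proof}

\begin{example}
After scaling, the theorem applies to the irreducible root lattices and their duals, to the Coxeter--Todd lattice, and to all Barnes--Wall lattices. It also applies to Construction A of any binary linear code with a transitive automorphism group, self-dual or not. The unimodular lattices $D_n^+$ with $4\mid n$ are covered as well. They satisfy $\Theta_{D_n^+}\geqslant\frac12\vartheta_3^n$, so excluding $\mathbb Z^n$ does not permit an exponentially smaller bound.
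\end{example}

\section{Arbitrary stable lattices}\label{general}

We use the following standard facts \cite{Stuhler,Grayson}; see also \cite[Section 2]{RS2}. The stable lattices of a given dimension form a compact set. Duals and orthogonal sums of stable lattices are stable. Every lattice has a canonical filtration $0=\Lambda_0\subset\Lambda_1\subset\ldots\subset\Lambda_r=\Lambda$ by primitive sublattices, in which $\Lambda_j/\Lambda_{j-1}$ is a stable lattice multiplied by $\sqrt{s_j}$, and $s_1<\ldots<s_r$. Here a quotient is identified with an orthogonal projection. Since a shifted Gaussian sum is at most the centred one,
\begin{equation}\label{filtration}
\Theta_\Lambda\leqslant\prod_{j=1}^r\Theta_{\Lambda_j/\Lambda_{j-1}}.
\end{equation}

Fix $n$, and let $M(y)$ be the maximum of $\Theta_\Lambda(y)^{1/\dim\Lambda}$ over the nonzero stable lattices of dimension at most $n$. This is a continuous function, and $M(1/y)=\sqrt y\,M(y)$ by \eqref{duality}. A nonzero sublattice $\Lambda'$ of such a stable lattice has $s_1\geqslant1$, and so \eqref{filtration} gives
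\begin{equation}\label{sublattices}
\Theta_{\Lambda'}(y)\leqslant M(y)^{\dim\Lambda'}.
\end{equation}
Both theorems of this section rest on Lemma \ref{moment-lemma} in Section \ref{technical-moment}.

\begin{theorem}\label{pointwise-theorem}
Let $\Lambda$ be a stable lattice of dimension $n$, and let $\gamma=e^\pi/(4\pi-1)$. Then
\[\Theta_\Lambda(y)\leqslant\left(1+\gamma\,e^{-\pi y}\right)^n\qquad\text{for }y\geqslant1,\]
and $\Theta_\Lambda(y)\leqslant1.00003^n\,\vartheta_3^n(y)$ for all $y\in\mathbb R_+$.
\end{theorem}

\begin{proof}
Given $y$, let $L$ be a lattice attaining $M(y)$, let $d=\dim L$, and put $\Phi=\Theta_L^{1/d}$. By \eqref{sublattices}, the hypothesis of Lemma \ref{moment-lemma} holds for $L$ with $\beta=1/M(y)$. The case $B=1$ of the lemma says that
\begin{equation}\label{key}
\frac1d\,\E\|X_{L,y}\|^2\geqslant1-\frac1{M(y)},
\end{equation}
or in other words that $\Phi'(y)\leqslant-\pi\left(\Phi(y)-1\right)$. Since $\Phi\leqslant M$ with equality at $y$, the upper left derivative of $e^{\pi y}\left(M(y)-1\right)$ is nonpositive at $y$. As this function is continuous and $y$ was arbitrary, the function is nonincreasing.

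At $y=1$, the dual lattice $L^\ast$ attains the maximum as well. By \eqref{duality}, the left-hand side of \eqref{key} is at most $1/(4\pi)$ for one of $L$ and $L^\ast$. Hence $M(1)-1\leqslant1/(4\pi-1)$, and the first claim follows. For $y\geqslant1$ we now have
\[\frac{M(y)}{\vartheta_3(y)}\leqslant\frac{1+\gamma\,e^{-\pi y}}{1+2\,e^{-\pi y}}\leqslant1+(\gamma-2)\,e^{-\pi}<1.00003.\]
The ratio on the left is invariant under $y\mapsto1/y$, which gives the second claim.
\end{proof}

\begin{theorem}\label{average-theorem}
Every stable lattice $\Lambda$ of dimension $n$ satisfies
\[\int\limits_0^\infty\left(\Theta_\Lambda^{1/n}(y)-1\right)\sqrt y\dd y\leqslant\frac{\zeta(3)}\pi=\int\limits_0^\infty\left(\vartheta_3(y)-1\right)\sqrt y\dd y.\]
\end{theorem}

\begin{proof}
The equality follows by termwise integration. Write $\Phi=\Theta_\Lambda^{1/n}$. If $\Lambda'\subset\Lambda$ has dimension at most $n-k$, then \eqref{duality} and \eqref{sublattices} give
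\[\frac{\Theta_{\Lambda'}(y)}{\Theta_\Lambda(y)}\leqslant y^{n/2}\,M(y)^{n-k}\leqslant y^{k/2}\,M(1/y)^n.\]
Thus Lemma \ref{moment-lemma} applies with $\beta=\sqrt y\,M(1/y)^n$. Fix $R>0$ and take $B=R/\sqrt y$. Using \eqref{covariance}, we obtain for small $y$
\[\frac1{2\pi}\geqslant y^{3/2}\sum_{b\leqslant R/\sqrt y}J(b)\left(\frac{\Phi(b^2y)}{\sqrt y\,\Phi(y)}-M(1/y)^n\right).\]

Let $y\to0$. Both $\sqrt y\,\Phi(y)$ and $M(1/y)$ tend to $1$. M\"obius inversion of $\sum_{b\mid k}J(b)=k^2$ gives $\sum_{b\leqslant x}J(b)\sim x^3/(3\zeta(3))$. Hence the measures $y^{3/2}\sum_bJ(b)\,\delta_{b\sqrt y}$ converge weakly on $[0,R]$ to $r^2\dd r/\zeta(3)$. Since $\Phi(r^2)$ is positive and lower semicontinuous, it follows that
\[\frac1{2\pi}\geqslant\frac1{\zeta(3)}\int\limits_0^R\left(\Phi(r^2)-1\right)r^2\dd r.\]
It remains to let $R\to\infty$ and to substitute $y=r^2$.
\end{proof}

\begin{remark}
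For $\Lambda=\mathbb Z$, $\beta=1/\vartheta_3(y)$ and $B\to\infty$, Lemma \ref{moment-lemma} becomes an equality. The gap between Theorem \ref{pointwise-theorem} and Conjecture \ref{main-conjecture} comes from discarding the terms $b\geqslant2$ in \eqref{key}. To use them one would need lower bounds for the theta function of the extremal lattice at the points $b^2y$.
\end{remark}

\section{Secrecy functions}\label{secrecy}

An integral lattice $\Lambda$ of dimension $n$ is $\ell$-modular if it is isometric to $\sqrt\ell\,\Lambda^\ast$. Its volume is then $\ell^{n/4}$. Its secrecy function and its modified secrecy function \cite{EHS,EHV} are
\[\Xi_\Lambda(y)=\frac{\vartheta_3^n(\sqrt\ell\,y)}{\Theta_\Lambda(y)}\qquad\text{and}\qquad
\widetilde\Xi_\Lambda(y)=\frac{\left(\vartheta_3(y)\,\vartheta_3(\ell y)\right)^{n/2}}{\Theta_\Lambda(y)}.\]

\begin{theorem}
Let $\ell\in\mathbb Z_+$, and let $\Lambda$ be an $\ell$-modular lattice of dimension $n$. Then $\widetilde\Xi_\Lambda(y)\geqslant1.00003^{-n}$ for all $y\in\mathbb R_+$. If $\Lambda$ has an irreducible automorphism group, then $\widetilde\Xi_\Lambda(y)\geqslant\Xi_\Lambda(y)\geqslant1$ for all $y\in\mathbb R_+$.
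\end{theorem}

\begin{proof}
Let $n_j$ be the dimensions of the quotients in the canonical filtration. Since $\Lambda$ is integral, $s_1\geqslant1$. The dual of the last quotient is a sublattice of $\Lambda^\ast$, and $\sqrt\ell\,\Lambda^\ast$ is integral, so that $s_r\leqslant\ell$. Also, $\sum n_j\log s_j=\frac n2\log\ell$.

The function $\log\vartheta_3(e^x)$ is convex on $\mathbb R$, as shown by Faulhuber and Steinerberger \cite{FS}. Together with \eqref{filtration} and Theorem \ref{pointwise-theorem}, this gives
\[1.00003^{-n}\,\Theta_\Lambda(y)\leqslant\prod_{j=1}^r\vartheta_3^{n_j}(s_jy)\leqslant\left(\vartheta_3(y)\,\vartheta_3(\ell y)\right)^{n/2}.\]
The same convexity gives $\widetilde\Xi_\Lambda\geqslant\Xi_\Lambda$, and the last inequality is Theorem \ref{irreducible-theorem} for $\ell^{-1/4}\Lambda$.
\end{proof}

Thus the orthogonal powers of $\mathbb Z\oplus\sqrt\ell\,\mathbb Z$, whose secrecy functions were studied in \cite{EHV}, are the worst $\ell$-modular lattices up to a factor $1.00003$ per dimension.

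\section{A technical lemma on convolutions}\label{technical-convolution}

\begin{lemma}\label{convolution-lemma}
Let $\Lambda$ be a lattice of dimension $n$ with an irreducible automorphism group, and let $\Phi=\Theta_\Lambda^{1/n}$. Then
\[\Phi(t)+2t\,\Phi'(t)\geqslant(\Phi\ast\Phi)'(t)\]
for all $t\in\mathbb R_+$, with equality when $n=1$.
\end{lemma}

For $\Lambda=\mathbb Z$, the Laplace transform of this identity is the differential equation of the hyperbolic cotangent.

\begin{proof}
By \eqref{covariance}, $0\leqslant-2u\,\Phi'(u)\leqslant\Phi(u)$, and $\Phi(u)=O(u^{-1/2})$ near $0$. Hence
\begin{equation}\label{convolution-formula}
(\Phi\ast\Phi)(t)=\int\limits_0^1t\,\Phi(t-t\theta)\,\Phi(t\theta)\dd\theta
\end{equation}
may be differentiated under the integral sign.

For $t,w\in\mathbb R_+$ and $\theta\in\mathbb R$, define
\[\Psi(t,\theta,w)=\Biggl(\,\sum_{x,v\in\Lambda}e^{-\pi\left(t\|z\|^2+w\|v\|^2\right)}\Biggr)^{1/n},\qquad z=x+\theta v,\]
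and let $G=\Psi+2t\,\Psi_t$, where subscripts denote partial derivatives. The terms of the sum define a discrete Gaussian $(z,v)$. Differentiation gives
\[\frac{n\Psi_t}\Psi=-\pi\,\E\|z\|^2,\qquad\frac{n\Psi_w}\Psi=-\pi\,\E\|v\|^2,\qquad\frac{n\Psi_\theta}\Psi=-2\pi t\,\E v^Tz,\]
and
\begin{align*}
\frac{n\Psi_{tw}}\Psi&=\pi^2\left(\Cov\left(\|z\|^2,\|v\|^2\right)+\frac1n\,\E\|z\|^2\,\E\|v\|^2\right),\\
\frac{n\Psi_{\theta\theta}}\Psi&=4\pi^2t^2\left(\Var(v^Tz)+\frac1n\left(\E v^Tz\right)^2\right)-2\pi t\,\E\|v\|^2.
\end{align*}
The symmetric matrix $\E zz^T$ commutes with the automorphisms of $\Lambda$, and so it is scalar. Moreover, $\|\E zv^T\|^2\geqslant(\E v^Tz)^2/n$. Lemma \ref{correlation-lemma} therefore yields
\begin{equation}\label{wave}
\Psi_{\theta\theta}\leqslant4t^2\,\Psi_{tw}+2t\,\Psi_w=2t\,G_w,
\end{equation}
with equality when $n=1$.

Fix $t$, let $b(\theta)=\max\left\{\varepsilon,t\theta(1-\theta)\right\}$, and integrate \eqref{wave} over the region $0\leqslant\theta\leqslant1$, $b(\theta)\leqslant w\leqslant R$. As $\Psi$ is even and $1$-periodic in $\theta$, the derivative $\Psi_\theta$ vanishes on the vertical sides. As $R\to\infty$, the function $G(t,\theta,R)$ tends uniformly to $\Phi(t)+2t\,\Phi'(t)$. We obtain
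\begin{equation}\label{flux}
\Phi(t)+2t\,\Phi'(t)\geqslant\int\limits_0^1\left(G+\frac{b'(\theta)}{2t}\,\Psi_\theta\right)\bigg|_{w=b(\theta)}\dd\theta.
\end{equation}
The part where $b=\varepsilon$ has length $O(\varepsilon)$, and there $0\leqslant G\leqslant\Psi\leqslant\Phi(t)\,\Phi(\varepsilon)$. Its contribution is $O(\sqrt\varepsilon)$.

On the parabola $w=t\theta(1-\theta)$ we have
\[t\|z\|^2+w\|v\|^2=t(1-\theta)\|x\|^2+t\theta\|x+v\|^2.\]
So $x_1=x$ and $x_2=x+v$ are independent, while $z=(1-\theta)x_1+\theta x_2$ and $v=x_2-x_1$. Let $\Phi_1,\Phi_1'$ be the values of $\Phi,\Phi'$ at $t(1-\theta)$, and $\Phi_2,\Phi_2'$ those at $t\theta$. The formulas above become
\[\Psi=\Phi_1\Phi_2,\quad\Psi_t=(1-\theta)^2\,\Phi_1'\Phi_2+\theta^2\,\Phi_1\Phi_2',\quad\Psi_\theta=2t\left(\theta\,\Phi_1\Phi_2'-(1-\theta)\,\Phi_1'\Phi_2\right).\]
Since $b'=t(1-2\theta)$, the integrand in \eqref{flux} equals
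\[\Phi_1\Phi_2+t(1-\theta)\,\Phi_1'\Phi_2+t\theta\,\Phi_1\Phi_2'.\]
This is the $t$-derivative of the integrand in \eqref{convolution-formula}, and the lemma follows on letting $\varepsilon\to0$.
\end{proof}

\section{Technical lemmas on second moments}\label{technical-moment}

Let $J(b)$ be the number of points of exact order $b$ in the torus $\mathbb C/\mathbb Z[i]$.

\begin{lemma}\label{moment-lemma}
Let $\Lambda$ be a stable lattice of dimension $n$, let $y\in\mathbb R_+$, and let $X=X_{\Lambda,y}$. Suppose that $\beta>0$ satisfies $\Prob(X\in\Lambda')\leqslant\beta^k$ whenever $1\leqslant k\leqslant n$ and $\Lambda'$ is a sublattice of dimension at most $n-k$. Then, for every $B\geqslant1$,
\[\frac1n\,\E\|X\|^2\geqslant\sum_{1\leqslant b\leqslant B}J(b)\left(\Prob(X\in b\Lambda)^{1/n}-\beta\right).\]
\end{lemma}

Without symmetry the covariance matrices in Section \ref{technical-convolution} need not be scalar. To compensate, we replace $w$ by a matrix which moves along a suitably chosen path, and $\theta$ by a complex variable. The following notation is used throughout the section.

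Put $t=1/y$ and $\Gamma=\Lambda^\ast+i\Lambda^\ast\subset\mathbb C^n$. This is a stable lattice of dimension $2n$, with dual $\Gamma^\ast=\Lambda+i\Lambda$. Let $\mathcal P$ be the cone of positive definite Hermitian $n\times n$ matrices. For $\omega=\omega_1+i\omega_2\in\mathbb C$ and $W\in\mathcal P$, define
\[Z(\omega,W)=\frac1{\Theta_{\Lambda^\ast}(t)}\sum_{x\in\Lambda^\ast}\sum_{v\in\Gamma}e^{-\pi\left(t\|z\|^2+v^\dagger Wv\right)},\qquad z=x+\omega_1v_1+\omega_2v_2,\]
where $v=v_1+iv_2$. Poisson summation, first in $x$ and then in $v$, gives
\begin{equation}\label{poisson}
Z(\omega,W)=\sum_{v\in\Gamma}e^{-\pi v^\dagger Wv}\,\E e^{2\pi i\re(\omega v^\dagger X)}
=\frac1{\det W}\,\E\sum_{u\in\Gamma^\ast}e^{-\pi(u+\omega X)^\dagger W^{-1}(u+\omega X)}.
\end{equation}
In particular, $Z$ is $\mathbb Z[i]$-periodic in $\omega$, and $1\leqslant Z(\omega,W)\leqslant Z(0,W)$.

The terms in the definition of $Z$ define a discrete Gaussian $(z,v)$. Put $\Sigma(\omega,W)=\pi\,\E vv^\dagger$, so that the derivative of $\log Z$ with respect to $W$ in a direction $H$ is $-\tr\Sigma H$. By \eqref{covariance},
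\begin{equation}\label{bounds}
0<\Sigma(\omega,W)\leqslant W^{-1}\qquad\text{and}\qquad\E zz^T\leqslant\frac I{2\pi t}.
\end{equation}
Our paths are the solutions $W,P\colon[0,T]\to\mathcal P$ of
\begin{equation}\label{ode}
\dot W=P^{-1},\qquad\dot P=-\Sigma(\omega,W),\qquad P(T)=I,
\end{equation}
where the dot denotes the derivative with respect to $\tau\in[0,T]$. Along a solution, $P$ decreases, and $\log\det P$ and $\log Z$ have the same derivative. Thus
\begin{equation}\label{determinant}
P(\tau)\geqslant I\qquad\text{and}\qquad\det P(\tau)=\frac{Z(\omega,W(\tau))}{Z(\omega,W(T))}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{moment-lemma}]
Fix $\beta'>\beta$, a small $\varepsilon>0$, and $T>0$. The implied constants below are independent of $\varepsilon$ and $T$. By Lemma \ref{path-lemma} below, for each $\omega\in\mathbb C$ and $w\in\mathbb R_+$ there is a unique solution of \eqref{ode} with $W(0)=wI$, and it depends smoothly on $\omega$ and $w$. Along this solution, let
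\[V(\omega,w)=\int\limits_0^T\left(\log Z(\omega,W)+\log\det\dot W-\tr\dot W+n\right)\dd\tau.\]
The function $V$ is smooth, and periodic in $\omega$. The first variation of the integral under a change $H(\tau)$ of the path is
\begin{equation}\label{first-variation}
\int\limits_0^T\left(\tr\dot PH+\tr(P-I)\dot H\right)\dd\tau=-\tr\left((P(0)-I)\,H(0)\right).
\end{equation}
We will show that $V(\cdot,\varepsilon)$ is small at $\sqrt2$, is large near the torsion points, and has a Laplacian bounded from above.

Let us begin with upper bounds. Suppose that $h\geqslant1$ is continuous and that $Z(\omega,W)\leqslant\det h(W)$ on $\mathcal P$. Since $\log\det(h(W)\dot W)\leqslant\tr(h(W)\dot W)-n$, we have
\[V(\omega,w)\leqslant\int\limits_0^T\tr\left((h(W)-I)\,\dot W\right)\dd\tau\leqslant n\int\limits_w^\infty(h(u)-1)\dd u.\]
Here we used that $\tr(f'(W)\dot W)$ is the derivative of $\tr f(W)$. The two cases of Lemma \ref{majorant-lemma} below now show that
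\begin{equation}\label{small}
V(\sqrt2,\varepsilon)\leqslant n\beta'\log\frac1\varepsilon+O(1),
\end{equation}
and that $V(\omega,w)$ is bounded above, independently of $T$, for all $\omega$ and all $w\geqslant\varepsilon$. On the other hand, \eqref{determinant} gives
\[V(\omega,w)\geqslant T\log Z(\omega,W(T))\geqslant0.\]
Hence the maximum $Z_T$ of $Z(\omega,W(T))$ over $\omega\in\mathbb C$ and $w\in[\varepsilon,1]$ tends to $1$ as $T\to\infty$.

Next, let $\omega_0$ be a point of order $b\leqslant B$, and let $|\omega-\omega_0|^2=\varepsilon$. Write $p_b=\Prob(X\in b\Lambda)$. If $X\in b\Lambda$, then $\omega_0X\in\Gamma^\ast$. So \eqref{poisson} and Jensen's inequality give
\[Z(\omega,wI)\geqslant w^{-n}\,p_b\,\E\bigl(e^{-\pi\varepsilon\|X\|^2/w}\bigm|X\in b\Lambda\bigr)\geqslant w^{-n}\,p_b\,e^{-O(\varepsilon/w)}.\]
By \eqref{first-variation}, \eqref{determinant} and the arithmetic-geometric mean inequality, for $w\in[\varepsilon,1]$,
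\[-\frac{\partial V}{\partial w}=\tr P(0)-n\geqslant n\left(\frac{Z(\omega,wI)}{Z_T}\right)^{1/n}-n
\geqslant\frac nw\left(\frac{p_b}{Z_T}\right)^{1/n}-O\!\left(1+\frac\varepsilon{w^2}\right).\]
Integrating, and recalling that $V(\omega,1)\geqslant0$, we get
\begin{equation}\label{large}
V(\omega,\varepsilon)\geqslant n\left(\frac{p_b}{Z_T}\right)^{1/n}\log\frac1\varepsilon-O(1).
\end{equation}

We turn to the Laplacian in $\omega$, with $w=\varepsilon$ fixed. Put
\[H_j=\frac{\partial W}{\partial\omega_j},\qquad H=H_1-iH_2,\qquad a=2tz+Hv.\]
The derivative of $t\|z\|^2+v^\dagger Wv$ with respect to $\omega_j$ is $q_j=2t\,v_j^Tz+v^\dagger H_jv$, and $q_1-iq_2=v^\dagger a$. When $V$ is differentiated twice, the terms containing $\partial^2W/\partial\omega_j^2$ cancel by \eqref{first-variation}, because $W(0)$ does not depend on $\omega$. What remains is
\begin{align*}
\Delta V&=\sum_{j=1}^2\int\limits_0^T\left(\pi^2\Var q_j-2\pi t\,\E\|v_j\|^2-\tr(P\dot H_jP\dot H_j)\right)\dd\tau\\
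&=\int\limits_0^T\left(\pi^2\Var(v^\dagger a)-\tr(P\dot HP\dot H^\dagger)\right)\dd\tau-2t\left(\tr P(0)-n\right).
\end{align*}
By Lemma \ref{variation-lemma} below, the last integral is at most $\mathcal E(0)-\mathcal E(T)$, where $\mathcal E=\pi\,\E a^\dagger Pa$. As $H(0)=0$, the bound \eqref{bounds} gives $\mathcal E(0)\leqslant2t\tr P(0)$. At $\tau=T$ the event $v=0$ has probability $1/Z(\omega,W(T))$, and given this event $z$ is distributed as $X_{\Lambda^\ast,t}$. By \eqref{duality},
\[\mathcal E(T)\geqslant\frac{4\pi t^2}{Z_T}\,\E\|X_{\Lambda^\ast,t}\|^2=\frac{2tn-4\pi\,\E\|X\|^2}{Z_T}.\]
Consequently $\Delta V\leqslant D_T$, where
\[D_T=2tn-\frac{2tn-4\pi\,\E\|X\|^2}{Z_T}\in[0,2tn].\]

Finally, let $g$ be Green's function of $\mathbb C/\mathbb Z[i]$, with $\Delta g=1-\delta_0$ and with the additive constant chosen so that $g\geqslant0$. Near the origin, $g(\omega)=-\frac1{2\pi}\log|\omega|+O(1)$. The function $\mu=D_T-\Delta V$ is nonnegative with integral $D_T$, and for some constant $c$,
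\[V(\omega,\varepsilon)=c+\int g(\omega-\omega')\,\mu(\omega')\dd\omega'.\]
In particular, $c\leqslant V(\sqrt2,\varepsilon)$.

Average this formula over the circle of radius $\sqrt\varepsilon$ about $\omega_0$, and sum over the points $\omega_0$ of order at most $B$. The average of $-\log|\omega-\omega'|$ over such a circle is at most $\frac12\log(1/\varepsilon)$, and any $\omega'$ is close to at most one of the points $\omega_0$. So the sum of the averages of $V-c$ is at most $\frac{D_T}{4\pi}\log(1/\varepsilon)+O(1)$. Together with \eqref{small} and \eqref{large}, this gives
\[n\sum_{b\leqslant B}J(b)\left(\left(\frac{p_b}{Z_T}\right)^{1/n}-\beta'\right)\log\frac1\varepsilon\leqslant\frac{D_T}{4\pi}\log\frac1\varepsilon+O(1).\]
Let $T\to\infty$, so that $Z_T\to1$ and $D_T\to4\pi\,\E\|X\|^2$. Then let $\varepsilon\to0$, and lastly $\beta'\to\beta$.
\end{proof}

\begin{lemma}\label{variation-lemma}
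Let $(W,P)$ solve \eqref{ode}, let $c\in\mathbb R$, and let $H(\tau)$ be a smooth family of complex $n\times n$ matrices. Put $a=cz+Hv$ and $\mathcal E=\pi\,\E a^\dagger Pa$, the expectations being taken at $(\omega,W(\tau))$. Then
\[\pi^2\Var(v^\dagger a)-\tr(P\dot HP\dot H^\dagger)\leqslant-\dot{\mathcal E}.\]
\end{lemma}

\begin{proof}
Let $A=\pi P^{1/2}\left(\E av^\dagger\right)P^{-1/2}$ and $K=P^{1/2}\dot HP^{1/2}$. Differentiating in turn the distribution, the matrix $P$ and the vector $a$, we find that
\[\dot{\mathcal E}=-\pi^2\Cov\left(a^\dagger Pa,v^\dagger P^{-1}v\right)-\pi^2\tr\left(\E aa^\dagger\,\E vv^\dagger\right)+2\re\tr KA^\dagger.\]
Lemma \ref{correlation-lemma}, applied to the vectors $P^{1/2}a$ and $P^{-1/2}v$, therefore gives
\[\pi^2\Var(v^\dagger a)\leqslant-\dot{\mathcal E}+2\re\tr KA^\dagger-\|A\|^2\leqslant-\dot{\mathcal E}+\|K\|^2.\]
Since $\|K\|^2=\tr(P\dot HP\dot H^\dagger)$, this is the claim.
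\end{proof}

\begin{lemma}\label{path-lemma}
For all $T>0$, $\omega\in\mathbb C$ and $W_0\in\mathcal P$, the system \eqref{ode} has a unique solution with $W(0)=W_0$. This solution depends smoothly on $\omega$ and $W_0$.
\end{lemma}

\begin{proof}
Let us first solve \eqref{ode} backwards from a given value $W(T)=W_1\in\mathcal P$. By \eqref{bounds}, the derivative of $\tr PW$ is $n-\tr\Sigma W\geqslant0$, so that $\tr PW\leqslant\tr W_1$. By \eqref{poisson} and \eqref{determinant},
\[\det PW\geqslant\frac{\Prob(X=0)}{Z(\omega,W_1)}.\]
The eigenvalues of $PW$ are positive, and hence they stay away from zero. It follows that the derivative of $\log\det W$, which is $\tr\left((PW)^{-1}\right)$, is bounded. As $W\leqslant W_1$, the matrix $W$ stays in a compact subset of $\mathcal P$, and then so does $P$. Thus the solution exists on all of $[0,T]$.

The smooth map $W_1\mapsto W(0)$ from $\mathcal P$ to itself is proper, because $P\geqslant I$ implies that $W(0)\leqslant W_1\leqslant W(0)+TI$. Let us show that its differential is injective. Let $(H,N)$ be the derivative of $(W,P)$ under a variation of $W_1$. Then $N=-P\dot HP$, $N(T)=0$ and $\tr H\dot N=\pi^2\Var(v^\dagger Hv)$. If $H(0)=0$, then Lemma \ref{variation-lemma} with $c=0$ gives
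\[0=\int\limits_0^T\frac{\mathrm d}{\mathrm d\tau}\tr HN\dd\tau=\int\limits_0^T\left(\pi^2\Var(v^\dagger Hv)-\tr(P\dot HP\dot H)\right)\dd\tau\leqslant-\pi\,\E\|H(T)v\|^2,\]
and so $H(T)=0$.

A proper local diffeomorphism of the convex set $\mathcal P$ to itself is a covering map, and hence a diffeomorphism. The smooth dependence follows from the implicit function theorem.
\end{proof}

\begin{lemma}\label{majorant-lemma}
Under the hypotheses of Lemma \ref{moment-lemma}, let either $\omega=0$ and $\alpha>1$, or $\omega=\sqrt2$ and $\alpha>\beta$. Then there are $c,C>0$ such that the function
\[h(u)=1+C\,e^{-cu}+\alpha\max\left\{\frac1u-1,\,0\right\}\]
satisfies $Z(\omega,W)\leqslant\det h(W)$ for all $W\in\mathcal P$.
\end{lemma}

\begin{proof}
By \eqref{bounds}, if one eigenvalue $w_j$ of $W$ increases while the other eigenvalues and all eigenvectors are kept fixed, then $Z$ decreases and $w_jZ$ increases. For an orthogonal projection $\Pi$ of $\mathbb C^n$ of complex rank $k\geqslant1$, put
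\[f_\delta(\Pi)=\delta^k\,Z\!\left(\omega,\delta\,\Pi+\delta^{-1}(I-\Pi)\right).\]
This decreases as $\delta$ decreases to $0$. Let $\Gamma_0=\Gamma\cap\Pi\,\mathbb C^n$. By the same monotonicity and \eqref{poisson}, for every $\eta>0$,
\[\lim_{\delta\to0}f_\delta(\Pi)\leqslant\eta^k\sum_{v\in\Gamma_0}e^{-\pi\eta\|v\|^2}\,\E e^{2\pi i\re(\omega v^\dagger X)}.\]

Let $\eta\to0$. If $\dim\Gamma_0<2k$, the right-hand side tends to $0$. Otherwise, by Poisson summation and bounded convergence, it tends to $\Prob(\omega\Pi X\in\Gamma_0^\ast)/\vol\Gamma_0$, where $\vol\Gamma_0\geqslant1$ because $\Gamma$ is stable. For $\omega=0$ this is at most $1$.

For $\omega=\sqrt2$, observe that $\re(v^\dagger X)$ is an integer for every $v\in\Gamma_0$, so that $\sqrt2\,\Pi X\in\Gamma_0^\ast$ forces $\Pi X=0$. The lattice $\Lambda\cap\ker\Pi$ has dimension at most $n-k$, since real vectors independent over $\mathbb R$ are independent over $\mathbb C$. The probability is therefore at most $\beta^k$.

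In all cases $\lim f_\delta(\Pi)<\alpha^k$. The functions $f_\delta$ are continuous and the projections form a compact set. Hence there is a single $\delta<1$ such that $f_\delta(\Pi)<\alpha^k$ for all $k\geqslant1$ and all $\Pi$ of rank $k$. Choose $c$ and $C$ so that
\[\Theta_\Gamma(u)\leqslant1+C\,e^{-cu}\quad\text{for }u\geqslant\delta,\qquad\text{and}\qquad C\,e^{-c/\delta}\geqslant\max\left\{\alpha,\delta^{-2n}\right\}.\]
Then $h\geqslant1$ everywhere, $h(u)\geqslant\alpha/u$ for $u\leqslant\delta$, and $h(u)\geqslant\delta^{-2n}$ for $u\leqslant1/\delta$.

Now let $W$ have eigenvalues $w_1\leqslant\ldots\leqslant w_n$, of which exactly $k$ are at most $\delta$. If $k=0$, then $Z\leqslant\Theta_\Gamma(w_1)\leqslant h(w_1)\leqslant\det h(W)$. If $k\geqslant1$ and no eigenvalue lies in $\left]\delta,1/\delta\right[$, then monotonicity gives $w_1\cdots w_k\,Z\leqslant\alpha^k$, which suffices. In the remaining case we raise the eigenvalues in $\left]\delta,1/\delta\right[$ to $1/\delta$, and obtain $w_1\cdots w_k\,Z\leqslant\delta^{-2n}\alpha^k$. The extra factor is absorbed by the value of $h$ at one of those eigenvalues.
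\end{proof}

\end{document}
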